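# Approximate Maximum Flow with Vertex Capacities in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In undirected graphs with edge capacities, approximate maximum flows have been computable in near-linear time for a decade. The algorithms rest on oblivious routings, which do not exist with useful quality when the capacities are on the vertices. For vertex capacities, the best bound on sparse graphs has remained $m^{1+o(1)}$, even for crude approximations.

We give a randomized algorithm that computes a $(1+\varepsilon)$-approximate maximum flow and minimum vertex cut in time $\tilde O(m/\varepsilon^2)$. The same bound follows for vertex-disjoint paths and for $s$-$t$ cuts in hypergraphs.

We build a vertex expander hierarchy whose losses add up over the levels instead of multiplying, by a device related to the idea of Chen, Meierhans, Probst Gutenberg and Saranurak [CMPS25] to release sink capacity in small installments. The flows needed for each level come from a dynamic program on the graph obtained by contracting the well-connected sets of the levels below.

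## 1 Introduction

Let $G$ be an undirected graph with $m$ edges and two non-adjacent vertices $s,t$. Every other vertex $v$ has a capacity $u(v)$. The vertex-capacitated maximum flow problem asks for the largest $s$-$t$ flow that sends at most $u(v)$ units through each $v$. Its dual asks for the cheapest vertex set that separates $s$ from $t$. The problem contains edge-capacitated flow, bipartite matching and hypergraph $s$-$t$ cut. It is also the basic subroutine in fast approximations of vertex separators and treewidth [CK19, BGS21].

For edge capacities, a $(1+\varepsilon)$-approximation takes time $\tilde O(m/\mathrm{poly}(\varepsilon))$ [She13, KLOS14, Pen16], where $\tilde O(\cdot)$ hides factors polylogarithmic in $m$. These algorithms use a linear operator that routes, or estimates the congestion of, every demand almost optimally. With vertex capacities, oblivious routing can lose a factor $\Omega(\sqrt n)$ [HKLR07].

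Algorithms for vertex capacities have therefore used dynamic shortest paths, interior point methods or length-constrained expanders. On sparse graphs, the fastest of them take time $m^{1+o(1)}$ [BGS21, CKL+22, HJL+25], with an overhead larger than every power of $\log m$. To our knowledge, it was open whether time $\tilde O(m)$ is possible even for unit capacities and a polylogarithmic approximation factor.

### 1.1 Our Contribution

We answer this question affirmatively. Throughout, "with high probability" means with probability $1-m^{-C}$ for any desired constant $C$.

**Theorem 1.1 (Vertex-Capacitated Flow).** *Let the capacities be integers in $[1,m^{O(1)}]$ and let $\varepsilon\in(0,1/2)$. There is a randomized algorithm that runs in time $\tilde O(m/\varepsilon^2)$ and with high probability returns a feasible $s$-$t$ flow $f$ and an $s$-$t$ vertex cut $Z$ with $u(Z)\le(1+\varepsilon)\,\mathrm{val}(f)$.*

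Edge capacities can be included by subdividing edges.

**Corollary 1.2.** *A $(1-\varepsilon)$-approximately maximum set of internally vertex-disjoint $s$-$t$ paths can be found in time $\tilde O(m/\varepsilon^2)$. A $(1+\varepsilon)$-approximate minimum $s$-$t$ cut of a hypergraph with total hyperedge size $p$ and polynomially bounded integer weights can be found in time $\tilde O(p/\varepsilon^2)$. Both algorithms succeed with high probability.*

The main structure behind Theorem 1.1 is a hierarchy. Assign a level to each vertex. A *class* is the set of all level-$i$ vertices in one connected component of the subgraph induced by levels at most $i$.

**Theorem 1.3 (Vertex Expander Hierarchy).** *Let $H$ be a graph of size $O(m)$ with capacities as above. In time $\tilde O(m)$, with high probability, one can compute levels in $\{0,\dots,O(\log m)\}$ and edge weights $c\ge 1/m$ such that:*

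1. *the edges at each vertex $v$ have total weight at most $\alpha\,u(v)$, where $\alpha=\tilde O(1)$;*
2. *every demand $d$ with $|d|\le u$ that sums to zero on each class can be routed with edge capacities $c$.*

Our algorithms are sequential, and we have not optimized the logarithmic factors. Appendix B reviews earlier work.

### 1.2 Our Techniques

We build the hierarchy from the bottom, as Li, Rao and Wang [LRW25] do for edge capacities. The vertices on the current top level are called terminals. A cut-matching game finds a separator of at most half their capacity, such that the terminals in each remaining component are well connected to each other. The separator becomes the next level.

The game needs vertex-capacitated flows. It is tempting to compute them by treating each lower class as a shortcut. But the congestion of a shortcut is then multiplied by the congestion of the game at every level, and the final quality is polynomial.

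**Sink Capacity in Installments.** The trimming algorithm of [CMPS25] solves $\log n$ flow problems and releases only a $1/\log n$ share of the sink capacity for each. Every problem thus finds unused room at every vertex. This device was later used to turn a multiplicative loss per level into an additive one in expander pruning [MPS25].

We use a similar device for the $L=O(\log m)$ levels of the hierarchy. The lower classes can absorb any imbalance that sums to zero on each class, so they provide sink capacity at each of their vertices. Each new level receives a $1/L$ share of this capacity and must route everything else on actual edges. The quality then obeys
$$\alpha_{i+1}\le(1+1/L)\,\alpha_i+\tilde O(1),$$
and stays polylogarithmic.

**Flows in the Contracted Graph.** We now need flows that are exactly conserved on every class and almost conserved at every vertex. Such flows may have very long paths, so bounded-height push-relabel does not find them.

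Our main observation is that contracting all classes leaves a graph of treedepth $O(\log m)$. In such a graph, negative cycles can be maintained exactly, in polylogarithmic time per cost change. Any sum of these cycles is conserved on every class.

To control individual vertices, we proceed in rounds. Each round raises the amount that should enter and leave each vertex by one installment. Exponential prices keep every vertex close to this schedule, and if the prices rule out further progress, they yield a vertex cut.

The pricing follows mixed packing and covering [You01], with randomized counters as in [KY14, CQ18]. The dynamic program is the elimination recurrence also used in contraction hierarchies [DSW16].

### 1.3 Roadmap

Section 3 shows how to add one level to the hierarchy. It uses a flow routine that is analyzed in Section 4. Appendix A derives the results stated above.

## 2 Preliminaries

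**Graphs.** We write $H[S]$ for an induced subgraph and $u(S)=\sum_{v\in S}u(v)$. Logarithmic factors and failure probabilities always refer to the size $m$ of the original input, also in calls on small subgraphs. All stored numbers have polylogarithmically many bits.

**Flows.** A flow $f$ assigns a nonnegative amount to each of the two orientations of each edge. Their sum on edge $e$ is $|f|(e)$. We write $\mathrm{in}_f(v)$ and $\mathrm{out}_f(v)$ for the amounts entering and leaving $v$, and say that $f$ routes the demand $\mathrm{out}_f-\mathrm{in}_f$. A demand is *routable within* $c$ if some flow with $|f|\le c$ routes it.

**Labelings.** A labeling of $H$ is a map $\lambda:V(H)\to\{0,\dots,L\}$. It defines classes as in Section 1.1. A demand is *balanced* if it sums to zero on every class. We use two properties.

- *Restriction.* Every class of an induced subgraph lies in a class of $H$. Hence a balanced demand of an induced subgraph, extended by zero, is balanced in $H$.
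- *Class forest.* For a class $K$, let $C(K)$ be the component that defines it. These components form a laminar family. Ordering the classes by inclusion of their components gives a forest with at most $L+1$ nodes on any root-to-leaf path. If $xy$ is an edge and $\lambda(x)\le\lambda(y)$, then the component of the class of $x$ lies in that of the class of $y$. So the two classes are equal, or one is an ancestor of the other.

**Tools.** We use four published results. The first three hold with high probability.

**Fact 2.1 ([She13, KLOS14, Pen16]).** *Let $c$ be edge capacities with polynomially bounded ratio. If $d$ is routable within $c$, then a flow routing $d$ with $|f|\le2c$ can be found in time $\tilde O(m)$.*

**Fact 2.2 ([KRV09]).** *Let $N\le m^{O(1)}$ be even. There is a cut player that proposes bisections of an $N$-element set for $R=O(\log^2m)$ rounds, in time $\tilde O(N)$ per round. Each bisection is answered by an arbitrary perfect matching across it. In the union of the matchings, every set $Y$ with $|Y|\le N/2$ has $\Omega(|Y|)$ leaving edges.*

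**Fact 2.3 ([SW19]).** *Given a multigraph of size $M$ and $\phi\in(0,1)$, one can partition its vertices in time $\tilde O(M/\phi)$ into clusters with $\tilde O(\phi M)$ edges between clusters. For every cluster $Y$ and every $Y'\subseteq Y$, at least $\phi\min(|Y'|,|Y\setminus Y'|)$ edges join $Y'$ to $Y\setminus Y'$.*

This is the usual conductance guarantee, after splitting clusters into connected components.

**Fact 2.4 ([ST83]).** *A flow on $M$ arcs decomposes into at most $M$ simple paths and cycles, where each path leads from a vertex of positive net outflow to one of negative net outflow. The value, first arc and last arc of every path can be listed in time $O(M\log M)$.*

## 3 The Lifting Step

Fix $H$ and $u$, and let $L=\lfloor\log_2u(V(H))\rfloor+1$. We maintain a labeling together with edge weights that certify all levels below the top one.

**Definition 3.1 (Certificate).** Let $\lambda$ take values in $\{0,\dots,i\}$, and call $T=\lambda^{-1}(i)$ the *terminals*. Edge weights $c$ are an *$\alpha$-certificate at stage $i$* if:

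- (a) $\sum_{e\ni v}c(e)\le\alpha\,u(v)$ for every $v$;
- (b) every balanced demand $d$ with $|d|\le u$ that vanishes on $T$ is routable within $c$.

The goal of this section is the following lemma.

**Lemma 3.2 (Lifting).** *There is $\beta=\tilde O(1)$, independent of $i$ and $\alpha$, with the following property. Given $\lambda$ and an $\alpha$-certificate $c$ at stage $i<L$, algorithm* Lift *computes in time $\tilde O(m)$ a labeling $\lambda'$ with values at most $i+1$ and weights $c'\ge c$. With high probability:*

1. *$T'=\lambda'^{-1}(i+1)$ satisfies $u(T')\le u(T)/2$;*
2. *$c'$ is a $((1+1/L)\alpha+\beta)$-certificate for $\lambda'$ at stage $i+1$.*

### 3.1 The Algorithm

The algorithm relies on the next lemma, which is proved in Section 4. It holds for an arbitrary labeling and makes no assumption on how well the classes are connected.

**Lemma 3.3 (Relaxed Flow).** *Let $H$ be a graph with $M=O(m)$ vertices and edges, positive capacities $u$, and a labeling with $O(\log m)$ levels. Join two new vertices $s,t$ to arbitrary subsets of $V(H)$. Let $F>0$ and $\varepsilon\le1/2$, and suppose that $1/\varepsilon$ and all ratios among $F$ and the capacities are $m^{O(1)}$.*

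*Then* RelaxedFlow *takes time $\tilde O(M/\varepsilon^2)$. With high probability it returns either an $s$-$t$ vertex cut $Z\subseteq V(H)$ with $u(Z)<F$, or a flow $f$ with $\mathrm{in}_f(s)=\mathrm{out}_f(t)=0$ such that:*

- *(i) $\mathrm{out}_f(s)\ge(1-\varepsilon)F$;*
- *(ii) $\mathrm{in}_f(v),\ \mathrm{out}_f(v)\le(1+\varepsilon)u(v)$ for all $v\in V(H)$;*
- *(iii) the error $\mathrm{err}=\mathrm{out}_f-\mathrm{in}_f$ on $V(H)$ is balanced and satisfies $|\mathrm{err}|\le\varepsilon u$.*

**Parameters.** Take $R$ from Fact 2.2 and let $\delta$ be a sufficiently small constant divided by $R$. Let $D=\lceil4L/\delta\rceil$ and $\kappa=2D$. Choose $\phi=1/\mathrm{polylog}\,m$ so that Fact 2.3 cuts at most $\delta N$ edges in any $N$-vertex graph of maximum degree $R$ with $N\le m^{O(1)}$. Finally, set
$$\varepsilon_0=\min\left\{\frac{\delta}{2\kappa},\ \frac{\phi}{2R\kappa L}\right\}.$$

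**Tokens.** The algorithm processes connected vertex sets $S$, called *pieces*. Let $\mu=u(T\cap S)>0$, let $m_S$ count the vertices and edges of $H[S]$, and put $\omega=\delta\mu/m_S$. Each terminal $v\in S$ receives $\lfloor u(v)/\omega\rfloor$ tokens. We remove one token if their total is odd. The number $N$ of tokens satisfies
$$(1-2\delta)\mu\le N\omega\le\mu\qquad\text{and}\qquad N\le m_S/\delta.$$

**The flow instance of a bisection.** Given a bisection $(A,B)$ of the tokens, take $H[S]$ with capacities $\kappa u$ and labeling $\lambda$. For a terminal $v$ with $a>0$ tokens in $A$, add a *source pendant* of capacity $a\omega$, adjacent to $v$ and $s$. Add *sink pendants* for $B$ and $t$ in the same way. All pendants get label $i+1$. The target value is $F=(1-\delta)N\omega/2$.

**Algorithm 1: Lift**

1. Set $T'\leftarrow\emptyset$. The initial pieces are the components of $H$.
2. For each piece $S$ that contains a terminal, play $R$ rounds of the game of Fact 2.2 on its tokens. In each round, call RelaxedFlow with accuracy $\varepsilon_0$ on the instance of the bisection.
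   - If it returns a cut $Z$, add $Z\cap S$ to $T'$, stop this game, and make the components of $H[S\setminus Z]$ new pieces.
   - If it returns a flow, extract a partial matching by Claim 3.5. Complete it with arbitrary *fake* edges, as in [CGL+20], and answer with the result.
3. A piece whose game lasts all $R$ rounds is *final*. Apply Fact 2.3 to the graph $W$ of its non-fake matching edges, and let $Y$ be the largest cluster. A terminal $v$ is *kept* if it has at least $u(v)/(2\omega)$ tokens in $Y$. Add the other terminals of the piece to $T'$.
4. Obtain $\lambda'$ by giving label $i+1$ to $T'$. On the edges of $H$, set
$$c'=(1+1/L)\,c+\frac2\phi\sum_f|f|,$$
where the sum ranges over the flows computed in the games of the final pieces.

### 3.2 Correctness

We condition on the success of all randomized calls. We begin with the two possible outcomes of a round.

**Claim 3.4.** *If a round returns a cut $Z$, then $u(Z\cap S)\le\mu/(2\kappa)$. Moreover, every component of $H[S\setminus Z]$ has terminal capacity at most $(1-\delta/4)\mu$.*

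*Proof.* The first bound follows from $\kappa\,u(Z\cap S)<F\le\mu/2$.

Call a pendant *alive* if neither it nor its terminal belongs to $Z$. The pendants at a terminal $v$ have total capacity at most $u(v)$. Hence the pendants that are not alive have total capacity at most that of $Z$, which is less than $(1-\delta)N\omega/2$.

So the alive source pendants have capacity at least $\delta N\omega/2\ge\delta\mu/4$, and so do the alive sink pendants. Since $Z$ separates $s$ from $t$, no component has alive pendants of both kinds. Each component therefore misses terminals of capacity at least $\delta\mu/4$. ∎

Now suppose that a round returns a flow $f$. We extend it to a flow $\hat f$ by adding a *hub* vertex for each class of $H[S]$ of level below $i$. For a vertex $v$ in such a class, send $\mathrm{err}(v)$ from the hub to $v$ if the error is positive, and $-\mathrm{err}(v)$ from $v$ to the hub otherwise. Since the error is balanced, $\hat f$ is conserved at all hubs and at all non-terminals of $S$.

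**Claim 3.5.** *In time $\tilde O(m_S)$ we can compute a matching between $A$ and $B$ that misses $O(\delta N)$ tokens and has the following property. Each matched pair has a path in $S$ and the hubs that joins the terminals of its two tokens. Sending $\omega$ units along all these paths uses at most $\hat f$ on every arc.*

*Proof.* Decompose $\hat f$ by Fact 2.4. A path that starts at $s$ and does not end at $t$ ends at a terminal or a pendant. The total absolute error at these vertices is at most $\varepsilon_0(\kappa\mu+\mu)\le\delta\mu$. So the $s$-$t$ paths have total value at least $(1-\varepsilon_0)F-\delta\mu$.

Divide their values by $1+\varepsilon_0$. By (ii), no pendant is now used beyond its capacity. Then round each value down to a multiple of $\omega$. There are $O(m_S)$ paths, so rounding loses $O(m_S\omega)=O(\delta\mu)$.

Each remaining portion of value $\omega$ matches a token of its first pendant to a token of its last pendant. Between these two pendants, the path stays in $S$ and the hubs, because it is simple. The total value is $N\omega/2-O(\delta\mu)$, and $\mu\le2N\omega$. ∎

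**Claim 3.6.** *We have $u(T')\le u(T)/2$.*

*Proof.* A piece with a terminal has $1\le\mu<2^L$. By Claim 3.4, the recursion therefore has at most $D$ generations of such pieces. The pieces of one generation are disjoint, so the cuts contribute at most $D\,u(T)/(2\kappa)=u(T)/4$.

Consider a final piece. Counting fake edges, $O(\delta RN)$ edges join different clusters. If all clusters had at most $N/2$ tokens, Fact 2.2 would give $\Omega(N)$ such edges. This is impossible by the choice of $\delta$. Thus $|Y|>N/2$, and Fact 2.2 applied to the complement of $Y$ gives $N-|Y|=O(\delta RN)$.

Let $y_v$ be the number of tokens of $v$ in $Y$. Then
$$\sum_{v\in T\cap S}\bigl(u(v)-\omega y_v\bigr)=\mu-\omega|Y|=O(\delta R\mu).$$
All terms are nonnegative, and a terminal that is not kept contributes more than $u(v)/2$. These terminals therefore have capacity $O(\delta R\mu)\le\mu/4$. Final pieces are disjoint, so together they contribute at most $u(T)/4$. ∎

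The next claim is where the new level spends its installment.

**Claim 3.7.** *Let $d$ be balanced for $\lambda'$, vanish on $T'$, and satisfy $|d|\le u$. Then $d$ is routable within $c'$.*

*Proof.* Write $d=d_0+d_1$, where $d_1$ is the part on level $i$. The classes of $\lambda'$ below the top are the classes of $H-T'$ under $\lambda$. By restriction, $d_0$ is balanced for $\lambda$. It also vanishes on $T$, so it is routable within $c$.

Every level-$i$ class of $\lambda'$ consists of kept terminals of a single final piece. Thus $d_1$ sums to zero on each final piece. In such a piece, spread $d_1(v)$ evenly over the tokens of $v$ in $Y$. Each token gets demand at most $2\omega$ in absolute value. By Fact 2.3 and the max-flow min-cut theorem, this demand can be routed in $W[Y]$ with at most $2\omega/\phi$ units per edge.

Replace every edge of $W$ by its path from Claim 3.5, traversed in the required direction. This routes $d_1$ through $H$ and the hubs. The paths of a round with flow $f$ load each edge by at most $(2/\phi)|\hat f|$.

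Now delete the flow on the hub edges. What remains is a flow in $H$, bounded by $(2/\phi)\sum_f|f|$, that routes $d_1-d_2$. Here $d_2$ is the demand that the hub edges routed. It vanishes on $T$. It is balanced for $\lambda$, by restriction and because hubs conserve flow.

Each vertex lies in at most one final piece, so (iii) gives
$$|d_2(v)|\le\frac2\phi\cdot R\cdot\varepsilon_0\kappa\,u(v)\le\frac{u(v)}L.$$
Hence $d_2$ is routable within $c/L$. The sum of the three flows routes $d$ within $c'$. ∎

### 3.3 Runtime

**Claim 3.8.** Lift *takes time $\tilde O(m)$.*

*Proof.* All parameters and their inverses are polylogarithmic. The capacities in each flow instance have polynomially bounded ratio, since $\omega\ge\delta/m_S$. A piece $S$ has $\tilde O(m_S)$ tokens, so its game and its decomposition take time $\tilde O(m_S)$. There are at most $D$ generations of disjoint pieces. ∎

### 3.4 Proof of Lemma 3.2

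Item 1 is Claim 3.6, and property (b) of the new certificate is Claim 3.7. By (ii), each flow has $\sum_{e\ni v}|f|(e)\le2(1+\varepsilon_0)\kappa\,u(v)\le4\kappa\,u(v)$. Each vertex is involved in at most $R$ flows of final pieces. So property (a) holds with $\beta=8R\kappa/\phi$. The time bound is Claim 3.8. ∎

## 4 Relaxed Flows

This section proves Lemma 3.3.

**Algorithm Description.** We merge $s$ and $t$ into one vertex $r$ with $u(r)=F$ and form a directed graph with these arcs:

- both orientations of each edge of $H$;
- $(r,v)$ for each neighbor $v$ of $s$, and $(v,r)$ for each neighbor $v$ of $t$;
- an *idle* arc $(v,v)$ for every $v\ne r$.

Idle arcs account for unused capacity, as in the classical reduction from disjoint paths to perfect matching. Every vertex $v$, including $r$, has an *entry port* and an *exit port*. Both ports $p$ have capacity $u_p=u(v)$. An arc $(x,y)$ *uses* the exit port of $x$ and the entry port of $y$.

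Let $\hat H$ be the multigraph obtained by contracting each class to a node, keeping all arcs. A *cycle* is a simple directed cycle of $\hat H$, possibly a loop. A cycle enters and leaves each node at most once, so it uses each port at most once.

Let $\eta=\varepsilon/20$ and let $\Gamma$ be a sufficiently large power of $m$. Set
$$Q=\left\lceil\eta^{-2}\ln\left(6\Gamma\,\frac{\sum_pu_p}{\min_pu_p}\right)\right\rceil=O(\varepsilon^{-2}\log m).$$
For integers $z$, fix integers $h(z)$ with
$$\eta^{-2}\cosh(\eta z)\le h(z)\le\eta^{-2}\cosh(\eta z)+2.$$
Since $2\cosh\eta-2\le2\eta^2$, we have
$$h(z+1)-2h(z)+h(z-1)\le2\cosh(\eta z)+4\le6\eta^2h(z).\tag{1}$$

The algorithm keeps a clock $\tau$ and an integer counter $k_p$ for each port, all initially zero. The clock is the number of installments released so far. The counter estimates how many of them have passed through $p$. The *price* of $p$ is
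$$\pi_p=h(k_p-\tau+1)-h(k_p-\tau).$$
Prices may be negative. The cost of an arc is the sum of the prices of its two ports.

**Algorithm 2: RelaxedFlow**

1. While $\tau<Q$:
   - (a) While some cycle $C$ has negative cost, let $q$ be the smallest capacity of a port it uses, and add $q$ units of flow along $C$. Draw $\theta$ uniformly from $(0,1]$. Increment $k_p$ for every port $p$ used by $C$ with $q/u_p\ge\theta$.
   - (b) If $\sum_pu_p\pi_p<0$, return the cut of Claim 4.1.
   - (c) Increment $\tau$.
2. Drop the idle arcs, divide the accumulated flow by $Q$, split $r$ back into $s$ and $t$, and return the result.

The algorithm aborts if $|k_p-\tau|>7\eta Q$ ever holds. In particular, all prices it uses are polynomially bounded. Truncating $\theta$ to $O(\log m)$ bits changes the distribution of an execution negligibly.

**Proof of Lemma 3.3.** We first analyze the two ways in which the algorithm can return.

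**Claim 4.1 (Cut).** *If the test in step (b) succeeds, an $s$-$t$ vertex cut of capacity less than $F$ can be found in time $\tilde O(M)$.*

*Proof.* Let $\ell(v)$ be the sum of the two prices at $v$. No cycle is negative, so no closed walk in $\hat H$ is negative. The idle arcs give $\ell(v)\ge0$ for $v\ne r$. With $\Delta=-\ell(r)$, the test says
$$\sum_{v\ne r}u(v)\ell(v)<F\Delta.$$
In particular, $\Delta>0$.

An $s$-$t$ path with interior $v_1,\dots,v_j$ gives a closed walk of cost $\ell(v_1)+\dots+\ell(v_j)-\Delta$. Hence every such path has $\ell$-length at least $\Delta$.

Use Dijkstra's algorithm to compute the distance $g(v)$ from $s$ to $v$, not counting $\ell(v)$. For $x\in[0,\Delta)$, let $Z_x=\{v:g(v)\le x<g(v)+\ell(v)\}$. On any $s$-$t$ path, the first interior vertex with $g(v)+\ell(v)>x$ exists and lies in $Z_x$. So $Z_x$ is a cut. Its average capacity over $x$ is at most $\sum_vu(v)\ell(v)/\Delta<F$. A sweep finds the cheapest one. ∎

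**Claim 4.2 (Flow).** *With high probability, the algorithm does not abort, and a returned flow satisfies (i)–(iii).*

*Proof.* Consider the potential $\Psi=\sum_pu_p\,h(k_p-\tau)$. When flow is added along $C$, each port $p$ used by $C$ is incremented with probability $q/u_p$. This increment changes $\Psi$ by $u_p\pi_p$. The expected change of $\Psi$ is therefore $q$ times the cost of $C$, which is negative.

When the clock advances, (1) shows that $\Psi$ changes by at most
$$-\sum_pu_p\pi_p+6\eta^2\Psi\le6\eta^2\Psi,$$
because the test in step (b) failed.

So $\Psi\,(1+6\eta^2)^{-\tau}$ is a nonnegative supermartingale. Its initial value is at most $3\eta^{-2}\sum_pu_p$. By the maximal inequality, with probability at least $1-1/\Gamma$ it never exceeds $\Gamma$ times this bound. As $h(z)\ge\eta^{-2}e^{\eta|z|}/2$, we then have at all times
$$e^{\eta|k_p-\tau|}\le6\Gamma\,\frac{\sum_{p'}u_{p'}}{u_p}\,e^{6\eta^2Q}\le e^{7\eta^2Q}.$$
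Thus the algorithm does not abort.

Next we compare the counters with the actual flow. Let $X_p$ be the total flow through $p$, divided by $u_p$. Whenever $X_p$ grows by $x$, the counter $k_p$ is incremented with probability $x$. Hence
$$(1+\eta)^{k_p}e^{-\eta X_p}\qquad\text{and}\qquad(1-\eta)^{k_p}e^{\eta X_p}$$
are nonnegative supermartingales starting at $1$. With high probability, all of them stay below $\Gamma\le e^{\eta^2Q}$. Taking logarithms gives
$$(1-\eta)k_p-\eta Q\le X_p\le(1+\eta)k_p+\eta Q.$$
At the end, $|k_p-Q|\le7\eta Q$ and $k_p\le2Q$. Therefore $|X_p-Q|\le10\eta Q=\varepsilon Q/2$.

After division by $Q$, every port carries $(1\pm\varepsilon/2)u_p$. This gives (i) and (ii). An idle arc contributes equally to both ports of its vertex, so $|\mathrm{err}(v)|\le\varepsilon u(v)$. Finally, the accumulated flow is a sum of cycles of $\hat H$, so the error sums to zero on each class. ∎

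It remains to implement step (a). A cycle can have polynomially many arcs, so we cannot afford to traverse it. Define the capacity of an arc as the smaller capacity of its two ports.

**Claim 4.3 (Cycle Structure).** *After $\tilde O(M)$ preprocessing, we can maintain a negative cycle $C$ of $\hat H$, whenever one exists, under changes of integer arc costs. Each of the following takes time $\tilde O(1)$:*

- *changing the cost of an arc;*
- *returning the smallest arc capacity on $C$;*
- *adding flow along $C$.*

*The arcs of $C$ with capacity at most a given threshold can be listed in time $\tilde O(1)$ each. The accumulated flow can be output in time $\tilde O(M)$.*

*Proof.* Put $r$ above the roots of the class forest. This gives a tree of height $O(\log m)$ in which the ends of every arc are *comparable*: they are equal, or one is an ancestor of the other. On any path or cycle, a node $K$ of least depth is an ancestor of all the other nodes. Indeed, an arc can leave the subtree of $K$ only towards a proper ancestor of $K$. We call $K$ the *top*.

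If $\hat H$ has $\nu$ nodes, replace each cost $x$ by $(\nu+1)x+1$. The negative cycles stay the same, and no cycle now has cost zero.

*The recurrence.* For an ordered pair $(I,J)$ of comparable nodes, let $d(I,J)$ be the minimum over the following *options*, or $\infty$ if there are none:

- the cost of an arc from $I$ to $J$;
- $d(I,K)+d(K,J)$, for a node $K$ strictly below both $I$ and $J$.

The values are defined in order of decreasing depth of the lower node of the pair. In total there are $\tilde O(M)$ pairs and options. Each pair keeps its options in a heap and selects a cheapest one.

If $d(I,J)$ is finite, expanding the selected options gives a walk from $I$ to $J$ of cost $d(I,J)$ whose interior lies strictly below both nodes. We store the smallest arc capacity on this walk.

Conversely, $d(I,J)$ is at most the cost of any simple path from $I$ to $J$ with such an interior, or any such cycle if $I=J$. To see this, split the path at the top of its interior and use induction on its length. It follows that a negative cycle exists exactly when some $d(I,I)$ is negative.

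*The cycle.* We maintain a deepest node $I$ with $d(I,I)<0$. All cycles strictly below $I$ then have positive cost. If the walk of $(I,I)$ repeated an interior node, removing closed subwalks would give a cheaper cycle with top $I$. This contradicts the previous paragraph. So the walk is a cycle, and we take it as $C$.

To list its arcs up to a threshold, expand the selected options recursively and skip pairs whose stored capacity exceeds the threshold. The recursion has depth $O(\log m)$.

*Cost changes.* Let $K_0$ be the lower end of the changed arc. Let $\Pi$ be the set of pairs both of whose nodes lie on the path from $K_0$ to the root. No option of a pair outside $\Pi$ refers to the changed arc or to a pair in $\Pi$. So only the $O(\log^2m)$ pairs of $\Pi$ are affected, and only $O(\log^3m)$ options change. We recompute them from the bottom up.

*Lazy flow.* Each pair stores a pending amount, which stands for flow along its current walk. To add flow along $C$, increase the pending amount of $(I,I)$. To *flush* a pair, move its amount to the arc or to the two pairs of its selected option.

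Before a cost change, flush the pairs of $\Pi$ from the top down. Afterwards they hold nothing, and the walks of all other pairs are unaffected by the change. The represented flow is therefore preserved. At the end, flush all pairs from the top down. ∎

**Claim 4.4 (Runtime).** RelaxedFlow *takes time $\tilde O(M/\varepsilon^2)$.*

*Proof.* By the abort rule, every counter is incremented $O(Q)$ times. Each iteration of step (a) increments the counter of a port of capacity $q$, so there are $O(MQ)$ iterations.

The ports to increment are found by listing the arcs of $C$ with capacity at most $q/\theta$. Each listed arc has at least one such port. An increment changes the costs of the arcs that use the port, which gives $O(MQ)$ cost changes overall. Each advance of the clock changes $O(M)$ costs. Claim 4.3 now gives total time $\tilde O(MQ)$. ∎

Claims 4.1, 4.2 and 4.4 together prove Lemma 3.3. ∎

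## A Proofs of the Main Results

### A.1 Building the Hierarchy

*Proof of Theorem 1.3.* Start with $\lambda\equiv0$ and $c\equiv1/m$. Every vertex is a terminal, so this is an $O(1)$-certificate at stage $0$. Apply Lemma 3.2 $L$ times.

The capacity of the terminals ends below $1$, so no terminals remain. Property (b) therefore covers every balanced demand with $|d|\le u$. The final quality is at most
$$(1+1/L)^L\,(O(1)+L\beta)=\tilde O(1).$$
The total time is $\tilde O(m)$. ∎

### A.2 From Relaxed Flows to Feasible Flows

*Proof of Theorem 1.1.* Assume that $s$ and $t$ are connected. If $\varepsilon<1/m$, a classical exact algorithm fits the time bound, so assume $\varepsilon\ge1/m$. Apply Theorem 1.3 to $H=G-\{s,t\}$, take $\alpha\ge1$, and set $\varepsilon'=\varepsilon/(100\alpha)$.

For a value $F$, call RelaxedFlow with accuracy $\varepsilon'$. Suppose it returns a flow $f$. Its error is balanced and bounded by $\varepsilon'u$, so $-\mathrm{err}$ is routable within $\varepsilon'c$. Fact 2.1 finds a flow $f'$ in $H$ that routes $-\mathrm{err}$ with $|f'|\le2\varepsilon'c$.

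The sum $f+f'$ is conserved at every vertex of $H$. It sends at most $(1+\varepsilon'+2\varepsilon'\alpha)u(v)$ through $v$. Dividing it by $1+3\varepsilon'\alpha$ gives a feasible flow of value at least
$$(1-4\varepsilon'\alpha)F=(1-\varepsilon/25)F.$$

For $F=1$, the call cannot return a cut, since every cut has capacity at least $1$. For $F=2u(V(H))$, it cannot return a flow, since every feasible flow has value at most $u(V(H))$. Binary search with $O(\log m)$ calls therefore finds values $1\le F<F'\le F+\varepsilon/4$ such that $F$ yields a flow and $F'$ yields a cut.

The capacity of this cut is at most $(1+\varepsilon/4)/(1-\varepsilon/25)\le1+\varepsilon$ times the value of the flow. Each call takes time $\tilde O(m/\varepsilon^2)$. ∎

*Proof of Corollary 1.2.* For disjoint paths, use unit capacities and split every vertex into an arc of capacity $1$. A fractional flow in this network can be rounded to an integral flow of at least the same value in time $\tilde O(m)$ [KP15]. The integral flow decomposes into the desired paths.

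For hypergraphs, use the incidence graph. Give each hyperedge node its weight as capacity, and give each ordinary vertex twice the total weight. The returned cut then consists of hyperedge nodes only. ∎

## B Review of Algorithms for Undirected Flows

**Edge Capacities.** Sherman [She13] and Kelner, Lee, Orecchia and Sidford [KLOS14] obtained almost-linear time by preconditioned gradient descent. Peng [Pen16] reduced the time to near-linear. Li, Rao and Wang [LRW25] built the preconditioner level by level, using the lower levels to solve the flow problems of the next one. Their construction is the closest precedent for Section 3, but its flow solver needs a linear congestion approximator. Recent work further speeds up expander decompositions and approximate flows [Vau26].

**Vertex Capacities.** Chuzhoy and Khanna [CK19] obtained time $n^{2+o(1)}$ for constant $\varepsilon$ by combining multiplicative weights with decremental shortest paths. Bernstein, Probst Gutenberg and Saranurak [BGS21] improved this to $m^{1+o(1)}$. Exact algorithms for directed graphs give $\tilde O(m+n^{1.5})$ [BLL+21] and $m^{1+o(1)}$ [CKL+22]. Haeupler, Jiang, Long, Saranurak and Wang [HJL+25] achieve $m^{1+o(1)}$ work and $m^{o(1)}$ depth in parallel. Several of these algorithms also handle costs, which ours does not.

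**Hierarchies and Shortcuts.** Expander hierarchies go back to Pătraşcu and Thorup [PT07], and Long and Saranurak [LS22] developed a vertex version. Shortcuts through well-connected sets, similar to our hubs, appear in [HJL+25, BBL+25], where they reduce the length of flow paths. In our algorithm the paths stay long. The hierarchy serves to make the contracted graph shallow, so that negative cycles can be maintained exactly.
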